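# An efficient approximation scheme for degree-bounded minimum spanning trees in Euclidean and doubling spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finding a shortest spanning tree of maximum degree 3 or 4 on points in the plane is NP-hard. Arora and Chang gave a quasi-polynomial-time approximation scheme in 2003, and the existence of a polynomial-time scheme has remained open. We give one. It works in every metric of fixed doubling dimension, allows individual degree bounds $b(v)\ge 3$, and never violates them. It runs in deterministic time $2^{\mathrm{poly}(1/\varepsilon)}n^{O(1)}$, or in randomized time $2^{\mathrm{poly}(1/\varepsilon)}n^{1+o(1)}$.

## 1. Introduction

Let $P$ be a set of $n$ points in a metric space, with distances $|uv|$ and integer degree bounds $b(v)$. A spanning tree on $P$ is *feasible* if every $v$ has degree at most $b(v)$. Write $w(\cdot)$ for total edge length. Let OPT be the minimum weight of a feasible tree, and MST the minimum weight of any spanning tree.

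### Previous results

In the Euclidean plane some minimum spanning tree has maximum degree at most 5 [17], and degree 2 is the travelling salesman path problem. The remaining cases are NP-hard: degree 3 by Papadimitriou and Vazirani [18], and degree 4 by Francke and Hoffmann [11]. Following work of Khuller, Raghavachari and Young [15], the best known guarantees are these.

| Setting | Ratio | Time | Source |
|---|---|---|---|
| Plane, degree 3 | 1.402 | polynomial | Chan [5] |
| Plane, degree 4 | 1.1381 | polynomial | Chan [5]; Jothi and Raghavachari [14] |
| Any Euclidean space, degree 3 | 1.514 | polynomial | Han, Ismailescu and Kim [13], improving Zbarsky [23] |
| Plane, degree 3 or 4 | $1+\varepsilon$ | quasi-polynomial | Arora and Chang [2] |

Singh and Lau [20] find a tree of weight at most OPT in any graph, but it may exceed each degree bound by one. The compendium [7] lists the planar problem as having a polynomial-time approximation scheme (PTAS). That entry predates [2] and, to my knowledge, rests on an early claim that was withdrawn.

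### New result

A metric has *doubling dimension* at most $d$ if every ball can be covered by $2^d$ balls of half the radius. Point sets in $\mathbb R^k$, under any norm, have doubling dimension $O(k)$.

**Theorem.** Fix $d$. Given an $n$-point metric of doubling dimension at most $d$, bounds $b(v)\ge3$, and $\varepsilon\in(0,1/2]$, a feasible tree of weight at most $(1+\varepsilon)\mathrm{OPT}$ can be computed

- deterministically in time $2^{\mathrm{poly}(1/\varepsilon)}n^{O(1)}$, and
- with probability at least $1/2$ in time $2^{\mathrm{poly}(1/\varepsilon)}n^{1+o(1)}$.

The exponents of $n$ do not depend on $\varepsilon$. The polynomial in $1/\varepsilon$ has degree $O(d)$.

In particular, the degree-3 and degree-4 problems in the plane have a PTAS.

### Method and credits

Arora's scheme for the travelling salesman problem [1] patches a solution so that it crosses each cell boundary only a few times. The usual patching of a tree does not preserve degrees.

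Bereg, Fleszar, Kindermann, Pupyrev, Spoerhase and Wolff [4] met a similar obstacle for non-crossing coloured Steiner trees. We take the aim of Lemma 6 from the first of their two ideas below; the second resembles a step of our construction.

1. **Portal-crossing reduction.** First make the solution portal-respecting. Then bound the number of passes through each portal by reconnecting it, with no increase in length.
2. **Shells.** Let branches attach to a cheap auxiliary tree, and restore feasibility by doubling that tree.

Their proofs use planarity, and their shell costs a constant fraction of the optimum. Our portal-crossing reduction (Lemma 6) uses flow potentials instead. Our shell surrounds a precomputed *backbone* of weight $O(\varepsilon)\,\mathrm{OPT}$.

We also use the adoptions and disjoint leaf paths of Fekete, Khuller, Klemmstein, Raghavachari and Young [9], Talwar's random hierarchy [22], and the notion of being badly cut from Cohen-Addad, Feldmann and Saulpic [6]. Simplifying a light spanner in advance goes back to Rao and Smith [19] and Klein [16]. Choosing radii that cut little is an idea of Bartal, Gottlieb and Krauthgamer [3].

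## 2. Preliminaries

Distance queries and arithmetic take unit time, and logarithms are base 2. Constants in $O(\cdot)$ may depend on $d$, except where we write $O(d)$. Let $\delta\le 1/2$ be a power of $1/2$. At the end we take $\delta=\Theta(\varepsilon)$.

We use the standard *packing bound*: for $a\le a'$, a ball of radius $a'$ contains at most $(4a'/a)^d$ points with pairwise distances greater than $a$.

A *$t$-spanner* is a graph on $P$ in which every pair $u,v$ is joined by a path of length at most $t|uv|$. We use the following published result.

**Light spanners** (Gottlieb [12]; Filtser and Solomon [10]). In fixed doubling dimension, a 2-spanner with $O(n)$ edges and weight $O(\mathrm{MST})$ can be computed in time $O(n\log n)$.

### Networks

Fix a root $r\in P$. Put $s(r)=b(r)$, and $s(v)=b(v)-2$ for $v\neq r$. Thus $s(v)\ge1$ for all $v$. A *network* is a directed multigraph on $P$ such that

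- **(N1)** every vertex is reachable from $r$;
- **(N2)** $\mathrm{out}(v)-\mathrm{in}(v)\le s(v)$ for every $v$.

A feasible tree, directed away from $r$, is a network. Replacing an arc by a directed walk with the same ends preserves (N2). So does adding two opposite arcs.

The next lemma is the adoption argument of [9] in directed form.

**Lemma 1.** A network $N$ with $a$ arcs can be converted, in time $O(a\log n)$, into a feasible tree of weight at most $w(N)$.

*Proof.* Let $A$ be a spanning arborescence of $N$ rooted at $r$, and let $Y=N-A$. Condition (N2) says
$$\deg_A(v)-b(v)\le \mathrm{in}_Y(v)-\mathrm{out}_Y(v).\tag{1}$$
Decompose $Y$ into arc-disjoint cycles and paths. Do so with exactly $(\mathrm{in}_Y(v)-\mathrm{out}_Y(v))^+$ paths ending at each $v$, and $(\mathrm{out}_Y(v)-\mathrm{in}_Y(v))^+$ starting there.

For each $v$ with $\deg_A(v)>b(v)$, select $\deg_A(v)-b(v)$ paths ending at $v$. This is possible by (1). Also by (1), if any paths start at $u$, their number is at most $b(u)-\deg_A(u)$.

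Start with the undirected tree $A$ and process the selected paths one at a time. For a path from $u$ to $v$, the vertex $v$ still has degree greater than $b(v)$. Choose a neighbour $x$ of $v$ that is not on the current tree path from $v$ to $u$, and replace $vx$ by $ux$.

The result is a tree. One unit of degree has moved from $v$ to $u$. The weight has grown by at most $|uv|$, which is at most the length of the selected path. The final tree is therefore feasible and weighs at most $w(A)+w(Y)$. Each step takes $O(\log n)$ time with dynamic trees [21]. ∎

Deleting an arc can violate (N2) at its head. The next lemma restores (N2) by deleting further arcs.

**Lemma 2.** Let $T$ be a feasible tree directed away from $r$. There are paths $Q(e)\subseteq T$, one starting with each arc $e$, such that:

1. $\sum_e w(Q(e))\le 2w(T)$;
2. for every set $X$ of arcs, $T-\bigcup_{e\in X}Q(e)$ satisfies (N2).

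*Proof.* Order the children of each vertex. Call a vertex *branching* if it has at least two children. The path $Q(e)$ begins with $e$. If the head of $e$ is branching, the path continues to its first child. After that it continues to the second child for as long as the current vertex is branching.

The tails $Q(e)-e$ are arc-disjoint. Indeed, start at any arc of a tail and walk upwards until reaching a first-child arc, possibly the starting arc itself. This is the first arc of the tail, and it determines $e$. Part 1 follows.

For part 2, (N2) can only fail at a vertex $v\ne r$ whose incoming arc was deleted. If $v$ is branching, the path containing that arc continues through $v$. So an outgoing arc was also deleted, and at most $b(v)-2$ remain. If $v$ is not branching, its out-degree is at most $1\le b(v)-2$. ∎

### Rounding the instance

Assume $n\geq2$. Scale so that the largest distance from $r$ is $4n/\delta$. Then $\mathrm{OPT}\ge4n/\delta$.

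Take a maximal set $P'\ni r$ with pairwise distances greater than 4. Assign every point to a nearest point of $P'$, forming clusters $P_x$ for $x\in P'$. Give $x$ the bound
$$b'(x)=2+\sum_{v\in P_x}(b(v)-2)\ge3 .$$

Map the arcs of an optimal tree to $P'$ and drop loops. Summing (N2) over each cluster shows that the result is a network for $(P',b')$. By Lemma 1, the new optimum is at most $\mathrm{OPT}+8n$.

Conversely, take a feasible tree for $(P',b')$ and replace each $x$ by a path through $P_x$. This path leaves exactly $b'(x)$ units of unused degree, to which we attach the edges at $x$. We obtain a feasible tree for $(P,b)$ at extra cost at most $8n$.

Both losses are $O(\delta)\mathrm{OPT}$. The set $P'$ inherits the packing bound and has doubling dimension at most $2d$. So from now on we assume that $P$ has at most $n$ points and that all distances between distinct points lie in $(4,2^L]$, where $L=O(\log(n/\delta))$ is an integer.

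## 3. A hierarchy with a cheap backbone

A *hierarchy* is a sequence of partitions $\mathcal P_0,\dots,\mathcal P_L$ of $P$, each refining the next. The first consists of singletons, and the last is $\{P\}$. The sets in $\mathcal P_i$ are the *cells of level $i$*. The cells of all levels form a rooted tree.

A pair $uv$ is *cut at level $i$* if $u$ and $v$ lie in different cells of level $i$. It is *bad* if it is cut at some level $i$ with $\delta2^i\ge|uv|$. Otherwise it is *good*. A component of a graph *crosses* a cell if it has vertices both inside and outside the cell.

For a sufficiently large constant $c_0$, set
$$h=\left\lceil c_0\left(\sqrt{\log n}+\log(1/\delta)\right)\right\rceil .$$
Each of $L$, $\log n$ and $1/\delta$ is at most $2^{O(h)}$.

**Proposition 3.** There are an 18-spanner $G$ of $P$ and a set of $2^{h^2}$ *seeds* with the following properties. From each seed one can compute, in time $n2^{O(h)}$, a hierarchy and a graph $B$ on $P$, called the *backbone*, such that:

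- **(D1)** Every level-$i$ cell has diameter at most $4\cdot2^i$ and at most $2^{O(d)}$ children.
- **(D2)** For a uniformly random seed, each fixed pair is bad with probability $O(\delta)$.
- **(D3)** $B$ contains every bad edge of $G$, and $w(B)=O(\delta)\,\mathrm{MST}$.

At least three quarters of the seeds pass a test that runs in the same time bound. We call these seeds *sparse*. For a sparse seed:

- **(D4)** For each level $i$, every ball of radius $2^i$ centred in $P$ meets $2^{O(h)}$ cells of level $i$.
- **(D5)** Every cell is crossed by $O(h\delta^{-d})$ components of $B$.

This proposition does not involve degree bounds. We prove it in Section 7.

## 4. Portal solutions

Choose a representative point in every cell, so that the representative of a non-leaf cell also represents one of its children. Let $g=2\log(1/\delta)$.

The *portals* of a level-$i$ cell $C$ are the representatives of the cells of level $\max(0,i-g)$ inside $C$. They include the representatives of $C$ and of its children. By (D1), every cell has at most $p=\delta^{-O(d)}$ portals.

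Let $H$ be the graph on $P$ that joins any two portals of the same cell. Its maximum degree is at most $(L+1)p=2^{O(h)}$.

**Lemma 4.** Every good pair $uv$ is joined in $H$ by a path of length at most $(1+64\delta)|uv|$.

*Proof.* Let $C$ be the lowest cell containing both points, and let $i$ be its level. The pair is cut at level $i-1$, so $2^i<2|uv|/\delta$.

Put $i'=\max(0,i-g)$. From $u$, walk in $H$ through the representatives of its cells at levels $0,1,\dots,i'$. This walk has length at most
$$\sum_{t=1}^{i'}4\cdot2^t\le8\delta^22^i\le16\delta|uv| .$$
Do the same from $v$. The two walks end at portals of $C$. These are equal or adjacent in $H$, and their distance is at most $(1+32\delta)|uv|$. ∎

The *shell* $B^{\leftrightarrow}$ consists of both orientations of every edge of $B$. A *portal solution* is a directed multigraph $N$, whose arcs are oriented edges of $H$, such that $N+B^{\leftrightarrow}$ is a network. The shell helps with reachability and has no effect on (N2).

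**Lemma 5.** Every seed admits a portal solution. For a uniformly random seed, the expected minimum weight of a portal solution is at most $(1+O(\delta))\mathrm{OPT}$.

*Proof.* Fix an optimal tree $T$ and its paths $Q(e)$ from Lemma 2. Let $R$ be the union of the paths $Q(e)$ over all bad arcs $e$. By (D2) and Lemma 2,
$$\mathbb E\,w(R)\le\sum_e\Pr[e\text{ is bad}]\,w(Q(e))=O(\delta)\,\mathrm{OPT}.$$
Moreover, $T-R$ satisfies (N2) and has only good arcs. Construct $N$ in two steps.

1. Replace each arc of $T-R$ by the directed path given by Lemma 4.
2. For each arc $uv$ of $R$, take a $u$–$v$ path in $G$ of length at most $18|uv|$. Its bad edges lie in $B$, by (D3). For each of its good edges, add to $N$ the path of Lemma 4 in both directions.

Both steps preserve (N2). For every arc $uv$ of $T$, there is a directed walk from $u$ to $v$ in $N+B^{\leftrightarrow}$, so (N1) holds. Finally,
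$$w(N)\le(1+64\delta)\bigl(w(T)+36\,w(R)\bigr).$$
Taking expectations proves the lemma. ∎

## 5. Portal-crossing reduction

We now bound how often an optimal portal solution uses an arc. The idea is that heavy traffic through a portal would force a nested sequence of vertex sets to double in size more than $\log n$ times.

**Lemma 6.** For a sparse seed, every arc of a minimum-weight portal solution has multiplicity at most $M=2^{O(h)}$.

*Proof.* Let $N$ be a minimum-weight portal solution. Take a spanning arborescence of $N+B^{\leftrightarrow}$ rooted at $r$, and let $A$ consist of its arcs that come from $N$. Every vertex is the head of at most one arc of $A$.

**Potentials.** Consider the linear program with a variable $y_{uv}\ge0$ for each of the two orientations of each edge of $H$:
$$\text{minimize }\sum|uv|\,y_{uv}\quad\text{subject to}\quad \mathrm{out}_y(v)-\mathrm{in}_y(v)\le s(v)-\mathrm{out}_A(v)+\mathrm{in}_A(v)\ \text{ for all }v.$$
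Its matrix is totally unimodular, so it has an integral optimum. Every integral feasible $y$ gives a portal solution $A+y$. Hence $y=N-A$ is optimal.

By duality and complementary slackness, there is $\pi:P\to\mathbb R_{\ge0}$ such that

- (a) $|\pi(u)-\pi(v)|\le|uv|$ for every edge $uv$ of $H$;
- (b) $\pi(v)=\pi(u)+|uv|$ whenever $y_{uv}>0$;
- (c) $\mathrm{out}_N(v)-\mathrm{in}_N(v)=s(v)$ whenever $\pi(v)>0$.

Fix $z\in P$ and put $F=\mathrm{out}_y(z)$. It suffices to show $F\le 2^{O(h)}$.

**Nested sets.** Let $q=\lceil\log n\rceil+2$. For $t=1,\dots,q$, put $\eta_t=1-t/q\in[0,1)$ and
$$U_t=\{x\in P:\ \pi(x)>\pi(z)+\eta_t|xz|\}.$$
Then $U_1\subseteq\dots\subseteq U_q$, and none of these sets contains $z$.

By (b), every arc of $y$ that leaves $z$ enters $U_t$. No arc of $y$ leaves $U_t$: if $u\in U_t$ and $y_{uv}>0$, then
$$\pi(v)=\pi(u)+|uv|>\pi(z)+\eta_t|uz|+|uv|\ge\pi(z)+\eta_t|vz| .$$

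The potential is positive on $U_t$. Summing (c) over $U_t$ and using $s\ge1$ gives
$$|U_t|+F\le\#\{\text{arcs of }A\text{ leaving }U_t\}.\tag{2}$$

**Counting the arcs in (2).** Call $v$ *exceptional* if some edge $uv$ of $H$ satisfies $|vz|<2q|uv|$. Let $\Lambda$ be the number of exceptional vertices.

Let $t<q$, and let $uv$ be an arc of $A$ with $u\in U_t$ and $v\notin U_{t+1}$. Then
$$\pi(u)>\pi(z)+\eta_t|vz|-|uv|,\qquad \pi(v)\le\pi(z)+(\eta_t-1/q)|vz| .$$
By (a), $|uv|>|vz|/q-|uv|$, so $v$ is exceptional.

Thus every arc of $A$ leaving $U_t$ ends in $U_{t+1}\setminus U_t$ or at an exceptional vertex. These arcs have distinct heads, so (2) yields
$$|U_{t+1}|\ge2|U_t|+F-\Lambda .$$
If $F>\Lambda$, then $U_1$ is nonempty and $|U_q|\ge2^{q-1}>n$, a contradiction. Hence $F\le\Lambda$.

**Bounding $\Lambda$.** An exceptional vertex $v$ and its witness $u$ are portals of one cell, say of level $i$. By (D1), this cell meets the ball of radius $8q2^i$ around $z$. That ball is covered by $O(q^d)$ balls of radius $2^i$ centred in $P$. By (D4),
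$$\Lambda\le(L+1)\cdot O(q^d)\cdot2^{O(h)}\cdot p=2^{O(h)}.\qquad∎$$

## 6. The algorithm

**Lemma 7.** For a sparse seed, a minimum-weight portal solution can be computed in time $n\cdot2^{O(\delta^{-O(d)}h\log h)}$.

*Proof.* Form a graph $\Gamma$ from $H$ as follows. For each component $K$ of $B$ with at least two vertices, add a *hub* vertex adjacent to all of $K$.

A directed multigraph $N$ on the edges of $H$ is a portal solution exactly when

- $N$ satisfies (N2), and
- $\Gamma$ has a spanning arborescence rooted at $r$ whose arcs on edges of $H$ all belong to $N$.

Hub edges may be used in either direction at no cost.

**A tree decomposition.** Index the bags by the tree of cells. The bag of $C$ contains the portals of $C$, and the hubs of the components that cross $C$ or a child of $C$. We check the requirements.

- A point $v$ occurs in an initial segment of the path from the leaf $\{v\}$ to the root, because representatives are nested.
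- The hub of $K$ occurs exactly on the paths from the leaves $\{v\}$, $v\in K$, to the lowest cell containing $K$.
- Each edge of $H$ lies in a bag by definition. A hub edge at $v$ lies in the bag of the leaf $\{v\}$.

So this is a tree decomposition of $\Gamma$ with $O(nL)$ bags. By (D1) and (D5), each bag has size at most $k=p+O(h\delta^{-d})$. It contains at most $p$ points of $P$.

**The dynamic program.** Pass to a nice tree decomposition in which each edge is introduced once and each bag is a subset of an original bag [8, Chapter 7]. When an edge is introduced, we choose whether, and in which direction, the arborescence uses it. For an edge of $H$ we also choose, and pay for, the multiplicities of its two orientations. By Lemma 6 these can be restricted to $\{0,\dots,M\}$. An orientation used by the arborescence must have positive multiplicity.

A state records:

1. the partition of the bag into components of the partial arborescence;
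2. for each bag vertex, whether it already has an incoming arborescence arc;
3. for each point of $P$ in the bag, its current value of $\mathrm{out}_N-\mathrm{in}_N$.

For each state we keep the minimum cost. At a join node, we merge the partitions and add the in-degrees, counters and costs. We reject any transition that closes an undirected cycle in the arborescence, gives a vertex two incoming arborescence arcs, or gives $r$ one. When a vertex is forgotten, we require an incoming arborescence arc unless it is $r$. If it is a point of $P$, we also check (N2).

An oriented forest in which $r$ has in-degree 0 and all other vertices have in-degree 1 is a spanning arborescence. So the program is correct.

Each counter has absolute value at most $(L+1)pM=2^{O(h)}$. There are therefore at most $(2k)^k2^{O(hp)}$ states per bag. The work per bag is polynomial in this number. ∎

**Proof of the Theorem.** For each seed, let $W$ be the minimum weight of a portal solution plus $2w(B)$. This is the weight of a network, so $W\ge\mathrm{OPT}$ by Lemma 1. By Lemma 5 and (D3),
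$$\mathbb E[W-\mathrm{OPT}]=O(\delta)\,\mathrm{OPT}.$$
By Markov's inequality, three quarters of the seeds satisfy $W\le(1+O(\delta))\mathrm{OPT}$. Hence at least half of all seeds satisfy this bound and are sparse.

Given a seed, the algorithm tests whether it is sparse. If so, it computes an optimal portal solution $N$ by Lemma 7. It then applies Lemma 1 to $N+B^{\leftrightarrow}$, which has $n2^{O(h)}$ arcs, and undoes the rounding of Section 2. For a suitable $\delta=\Theta(\varepsilon)$, at least half of the seeds yield a feasible tree of weight at most $(1+\varepsilon)\mathrm{OPT}$.

Since $h\log h=O((\log n)^{0.6}+1/\delta)$, the time per seed is at most $n2^{a(\log n)^{0.6}}$ for some $a=O(\varepsilon^{-O(d)})$. Comparing $a$ with $(\log n)^{0.2}$ shows that
$$a(\log n)^{0.6}\le a^4+(\log n)^{0.8}.$$
So one random seed takes time $2^{\mathrm{poly}(1/\varepsilon)}n^{1+o(1)}$.

The deterministic algorithm tries all $2^{h^2}=n^{O(1)}2^{O(\log^2(1/\varepsilon))}$ seeds and returns the lightest tree found. ∎

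## 7. Proof of Proposition 3

The bad edges of a light spanner are cheap, but too many of them may cross one cell. We link them into few components. Linking at every scale would cost an extra factor $L$, so we link only through a set of marked nodes of total size $O(\mathrm{MST})$.

### 7.1 Nets and the spanner

Greedily construct nets $Z_L\subseteq\dots\subseteq Z_0=P$. Points of $Z_i$ are more than $2^i$ apart, and every point of $P$ is within $2^i$ of $Z_i$.

A *node* is a pair $\alpha=(z,i)$ with $z\in Z_i$. It has centre $z_\alpha=z$, level $i$ and size $\ell_\alpha=2^i$. For $i<L$, choose as its parent a node $(z',i+1)$ with $|zz'|\le2^{i+1}$. If $\beta$ is an ancestor of $\alpha$, then
$$|z_\alpha z_\beta|\le2(\ell_\beta-\ell_\alpha).\tag{3}$$

Take a light 2-spanner. For each of its edges $uv$, choose $i$ with $2^i\le|uv|<2^{i+1}$. Let $u_t$ and $v_t$ be the centres of the level-$t$ ancestors of $(u,0)$ and $(v,0)$. Replace $uv$ by the walk
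$$u_0,u_1,\dots,u_i,v_i,\dots,v_1,v_0,$$
omitting steps of length zero. By (3), this walk has length at most $9|uv|$. The resulting graph $G$ is an 18-spanner of weight $O(\mathrm{MST})$.

Each edge $e$ of $G$ joins two points of some $Z_t$ and satisfies $2^t<|e|\le6\cdot2^t$. Fix such a $t$, and *assign* $e$ to the level-$t$ node centred at one of its ends.

### 7.2 Marked nodes

Process the nodes bottom-up. *Mark* $\alpha$ if an edge is assigned to it, or if its topmost marked proper descendants have total size at least $2\ell_\alpha$. For a marked node $\alpha$, let $\alpha^+$ be its nearest marked proper ancestor, if there is one. The marking has two properties.

- **(M1)** For every node $\beta$, the topmost marked nodes of the subtree rooted at $\beta$ have total size at most $2\ell_\beta$.
- **(M2)** The total size $S$ of all marked nodes is at most $2w(G)$.

For (M1), either $\beta$ is marked and the total is $\ell_\beta$, or $\beta$ failed the second marking rule.

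For (M2), the nodes with an assigned edge have total size at most $w(G)$. Each marked node $\alpha$ counts towards the second rule of at most one marked node, namely $\alpha^+$. So the other marked nodes have total size at most $S/2$. Hence $S\le w(G)+S/2$.

### 7.3 Spheres and the backbone

For each node $(z,j)$ with $j<L$, we will choose a radius $\rho\in[2^j,2^{j+1})$. This defines a *sphere* $\sigma$ of level $j$ with centre $z$. We say that $\sigma$

- *passes within $t$* of $x$ if $\bigl||zx|-\rho\bigr|\le t$;
- *separates* $u$ and $v$ if exactly one of them is at distance at most $\rho$ from $z$;
- *hits* a marked node $\alpha$ if $\ell_\alpha\le\delta2^j$ and $\sigma$ passes within $6\ell_\alpha$ of $z_\alpha$.

A sphere that separates $u$ and $v$ passes within $|uv|$ of both.

Suppose $\sigma$ hits $\alpha$. If $\alpha^+$ exists and has size at most $\delta2^j$, then $\sigma$ also hits $\alpha^+$, by (3). Otherwise we call $\alpha$ a *top node* of $\sigma$.

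Define a graph $B_\sigma$ as follows. For every node $\alpha$ hit by $\sigma$, include the edges assigned to $\alpha$. Unless $\alpha$ is a top node, also include the *link* $z_\alpha z_{\alpha^+}$, omitting it if its ends coincide. In $B_\sigma$, the centre of every hit node is connected to the centre of a top node. The backbone is
$$B=\bigcup_\sigma B_\sigma .$$

### 7.4 Choosing the radii

We first compute two averages, with each radius uniform in its interval. A level-$j$ sphere with centre $z$ then hits $\alpha$ with probability at most $12\ell_\alpha/2^j$. It can do so only if $|zz_\alpha|\le5\cdot2^j$.

**Number of top nodes.** If $\delta2^j<1$, no node is hit. Otherwise, each top node is a topmost marked node in the subtree of some node of size $\delta2^j$. By (3) and packing, only $O(\delta^{-d})$ such subtrees are relevant. By (M1), their topmost marked nodes have total size $O(\delta^{-d}\cdot\delta2^j)$. So the expected number of top nodes of $\sigma$ is $O(\delta^{-d})$.

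**Weight.** By packing, only $O(1)$ spheres of each level can hit a given $\alpha$. So for any $t>0$, the expected number of spheres that hit $\alpha$ and whose level satisfies $\delta2^j\ge t$ is $O(\delta\ell_\alpha/t)$.

Taking $t=\ell_\alpha$ shows that each edge assigned to $\alpha$ is included $O(\delta)$ times in expectation. Taking $t=\ell_{\alpha^+}$ shows that the link of $\alpha$, which has length at most $2\ell_{\alpha^+}$, contributes expected weight $O(\delta\ell_\alpha)$. By (M2),
$$\sum_\sigma\mathbb E\,w(B_\sigma)=O(\delta)\,\mathrm{MST}.\tag{4}$$

**Admissible radii.** Call a radius *admissible* for $\sigma$ if both $w(B_\sigma)$ and the number of top nodes are at most four times their means. By Markov's inequality, the admissible radii make up at least half of the interval.

Put $m=2^h$ and split the interval into $2m$ equal parts. At least $m$ parts contain an admissible radius. Choose admissible radii $\rho_\sigma(a)$ from $m$ different parts, indexed by the elements $a$ of the field $\mathbb F_m$.

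**Seeds.** A seed is a polynomial $f$ over $\mathbb F_m$ of degree less than $h$. There are $2^{h^2}$ of them. Identify the levels with distinct field elements, and give each level-$j$ sphere $\sigma$ the radius $\rho_\sigma(f(j))$. For a random seed, the values $f(j)$ are uniform and $h$-wise independent.

For every $x\in P$ and $t>0$,
$$\Pr[\text{some level-}j\text{ sphere passes within }t\text{ of }x]=O(t/2^j+1/m).\tag{5}$$
This is trivial for $t\ge2^j$. For smaller $t$, only $O(1)$ spheres are relevant, and an interval of length $2t$ meets $O(mt/2^j+1)$ of the parts.

### 7.5 The hierarchy, and (D1)–(D3)

Fix an order on $P$. For each $j<L$, label every point with the first $z\in Z_j$ whose closed ball, of the radius chosen for $(z,j)$, contains it. Two points share a level-$i$ cell if their labels agree at all levels $j$ with $i\le j<L$. Consequently:

> $(*)$ A pair cut at level $i$ is separated by a sphere of level at least $i$.

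**(D1).** Level-$i$ cells have diameter at most $4\cdot2^i$. In particular, level-0 cells are singletons. The level-$i$ labels that occur in one cell of level $i+1$ lie in a ball of radius $10\cdot2^i$. By packing, there are $2^{O(d)}$ of them.

**(D2).** By $(*)$, a bad pair $uv$ is separated by a sphere whose level $j$ satisfies $\delta2^j\ge|uv|$. Summing (5) over these levels gives probability $O(\delta+L/m)=O(\delta)$.

**(D3).** The weight bound follows from (4) and admissibility. Let $e$ be a bad edge of $G$, assigned to $\alpha$. Some sphere $\sigma$ with $\delta2^j\ge|e|>\ell_\alpha$ separates its ends. It passes within $|e|\le6\ell_\alpha$ of $z_\alpha$. So it hits $\alpha$, and $e\in B_\sigma$.

### 7.6 Sparse seeds, and (D4)–(D5)

Let $J(x,i)$ be the set of levels $j\ge i$ at which some sphere passes within $16\cdot2^i$ of $x$. Call a seed *sparse* if $|J(x,i)|\le2h$ for all $x\in P$ and all levels $i$.

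By (5), each level $j\ge i+h$ belongs to $J(x,i)$ with probability $O(1/m)$. If $|J(x,i)|>2h$, then at least $h$ such levels belong to it. By $h$-wise independence, this has probability at most
$$\bigl(O(L)/m\bigr)^h\le2^{-h^2/2}\le\frac1{4n(L+1)},$$
provided $c_0$ is large enough. By a union bound, at least three quarters of the seeds are sparse.

Fix a sparse seed. Let $\Sigma(x,i)$ be the set of spheres of level at least $i$ that pass within $16\cdot2^i$ of $x$. By packing, each level contributes $O(1)$ spheres, so $|\Sigma(x,i)|=O(h)$.

**(D4).** Consider two points within $2^i$ of $x$. By $(*)$, they share a level-$i$ cell unless a sphere of $\Sigma(x,i)$ separates them. So the ball meets at most $2^{|\Sigma(x,i)|}=2^{O(h)}$ such cells.

**(D5).** Let $C$ be a level-$i$ cell and fix $x\in C$. We claim that every component $K$ of $B$ that crosses $C$ contains

- a point of $Z_i\cap C$, or
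- the centre of a top node of a sphere in $\Sigma(x,i)$.

There are $O(1)$ points of the first kind, by packing. There are $O(h\delta^{-d})$ of the second kind, by admissibility. So the claim implies (D5).

To prove it, take an edge $e$ of $K$ with exactly one end $u$ in $C$. Choose $\sigma$ with $e\in B_\sigma$.

*Case 1: $\sigma$ has level less than $i$.* One end of $e$ is the centre of a node $\beta$ hit by $\sigma$, with $|e|\le6\ell_\beta$. For an assigned edge, take the node it is assigned to. For a link, take the upper node. In both cases $\ell_\beta\le\delta2^i$.

By $(*)$, some sphere $\tau$ of level at least $i$ separates the ends of $e$. Hence $\tau$ hits $\beta$, and $K$ contains the centre of a top node of $\tau$. Moreover, $\tau$ passes within $|e|+4\cdot2^i\le16\cdot2^i$ of $x$, so $\tau\in\Sigma(x,i)$.

*Case 2: $\sigma$ has level at least $i$.* There is a node $\alpha$ hit by $\sigma$, of some level $t$, such that $z_\alpha$ is an end of $e$, $u\in Z_t$, and $|uz_\alpha|\le6\cdot2^t$. For an assigned edge, take the node it is assigned to. For a link, take the node centred at $u$.

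If $t\ge i$, then $u\in Z_i\cap C$. If $t<i$, then $\sigma$ passes within $12\cdot2^t+4\cdot2^i\le16\cdot2^i$ of $x$. So $\sigma\in\Sigma(x,i)$, and $K$ contains the centre of one of its top nodes. This proves the claim.

### 7.7 Construction time

Build the nets from the top down. For every point and every level $j$, maintain the list of the $O(1)$ points of $Z_j$ within distance $32\cdot2^j$. Each such net point is a child of a node on the list for level $j+1$. So each level takes $O(n)$ time. The same procedure finds the set $P'$ of Section 2.

There are $O(nL)$ nodes, spheres and edges of $G$. The lists identify the $O(nL^2)$ pairs of a sphere and a node that it might hit. For each sphere, $w(B_\sigma)$ and the number of top nodes are step functions of the radius, with two breakpoints per pair. Sorting the breakpoints gives the means and the admissible radii.

The lists also give the labels and the sets $J(x,i)$, and hence the sparseness test. The total time is $n\cdot\mathrm{poly}(L,m)=n2^{O(h)}$. This completes the proof of Proposition 3. ∎

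## 8. Scope

The hypothesis $b(v)\ge3$ is used in Lemma 2 and in inequality (2). Instances in which some vertices have bound 1 or 2 are not covered. The polynomial-time ratios in Section 1 are proved relative to MST, and the bound of [13] also holds in unbounded dimension. Our theorem improves on them as approximation algorithms in every fixed dimension, but it does not determine the worst-case ratio OPT/MST.
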